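\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{times}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{Coro}[Theo]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemm}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{exam}[subsection]{Example}

\def\F{{\mathbb F}}
\def\A{{\mathbb A}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\Gm{{\mathbb G}_m}
\def\cH{{\mathcal H}}
\def\cL{{\mathcal L}}
\def\cX{{\mathcal X}}
\def\tR{\tilde{R}}
\def\tB{\tilde{B}}
\def\bK{\bar{K}}
\def\pf{{\rm perf}}
\def\Aut{{\rm Aut}}
\def\Alb{{\rm Alb}}
\def\Spec{{\rm Spec}}
\def\dv{{\rm div}}
\def\ra{\rightarrow}

\title[Morphisms to affine schemes]{Reconstruction of morphisms to affine schemes in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Hom-form of the anabelian conjecture for all normal affine
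varieties over algebraically closed fields of characteristic $p$: an open
homomorphism of geometric fundamental groups either factors through a curve or
comes from a morphism of perfections. We extend this to homomorphisms which are
not open and to arbitrary connected affine targets. As a consequence, the section
conjecture holds for every connected affine scheme over a normal affine
variety of dimension $\ge 2$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $p$ be a prime, $\F=\overline{\F}_p$, and $k\supset \F$ any algebraically
closed field. Consider a normal variety $X$ over $k$, with function field $K$,
absolute Galois group $G_K$ and perfection $X^\pf$, and a connected affine
scheme $Y=\Spec(R)$ over $\F$. A morphism of schemes $f\colon X^\pf\ra Y$ induces
a continuous homomorphism of \'etale fundamental groups
$$
\Psi\colon \pi_1(X)\ra \pi_1(Y),
$$
defined up to conjugation. It does not change when $f$ is composed with an integral
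power of the absolute Frobenius of $X^\pf$. We ask which homomorphisms
arise in this way.

The {\em rank} of $f$ is the transcendence degree over $k$ of the field generated
by $k$ and $f^*(R)$. We call $\Psi$ {\em open} if its image is open. We say that
it {\em factors through a curve} if $G_K\ra \pi_1(Y)$ factors through
$G_K\ra G_{k(C)}$, for some one-dimensional subfield $k(C)$ which is algebraically
closed in $K$.

\begin{Theo}
\label{thm:open}
Let $Y$ be a normal affine variety of positive dimension over an algebraically
closed field $l\supset\F$, and let $\Psi\colon\pi_1(X)\ra\pi_1(Y)$ be an open
homomorphism. Then exactly one of the following holds:
\begin{itemize}
\item $\Psi$ factors through a curve;
\item $\Psi$ is induced by a morphism $X^\pf\ra Y$ of rank $\ge 2$.
\end{itemize}
The morphism is dominant, lies over an embedding $l\hookrightarrow k$, and is
unique up to Frobenius.
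\end{Theo}

For instance, if $k=l=\F$ and $\dim(Y)\ge 2$, then dominant morphisms $X^\pf\ra Y$,
modulo Frobenius, are in bijection with conjugacy classes of open homomorphisms
which do not factor through a curve. No Galois action, no inertia subgroups and
no hyperbolicity are involved: $Y$ may be an affine space.

It is enough to test two coordinates of $Y$. Call $\Psi$ {\em nondegenerate} if, for some
morphism $Y\ra\A^2_\F$, the composite $\pi_1(X)\ra\pi_1(\A^2_\F)$ is open and does not
factor through a curve.

\begin{Theo}
\label{thm:all}
Let $Y$ be an arbitrary connected affine scheme over $\F$. The functor $\pi_1$
gives a bijection between
\begin{itemize}
\item morphisms $X^\pf\ra Y$ of rank $\ge 2$, modulo Frobenius, and
\item nondegenerate homomorphisms $\pi_1(X)\ra\pi_1(Y)$, modulo conjugation.
\end{itemize}
\end{Theo}

Here $Y$ need not be normal, irreducible or noetherian, and the morphisms need
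not be dominant.

\begin{Coro}[Sections]
\label{coro:section}
Assume that $X$ is affine of dimension $\ge 2$, and let $Y$ be a connected
affine scheme over $X$. Then $X$-morphisms $X^\pf\ra Y$ are in bijection with
conjugacy classes of sections of $\pi_1(Y)\ra\pi_1(X)$.
\end{Coro}

\begin{Coro}[Isomorphisms]
\label{coro:isom}
Assume that $X$ is affine of dimension $\ge 2$, and let $Y$ be as in
Theorem~\ref{thm:open}. Every isomorphism $\pi_1(X)\simeq\pi_1(Y)$ is induced by an
isomorphism $X^\pf\simeq Y^\pf$, unique up to Frobenius. In particular,
$$
{\rm Out}(\pi_1(X))=\Aut(X^\pf)/{\rm Frob}^{\Z}.
$$
\end{Coro}

\begin{Coro}[Arbitrary ground fields]
\label{coro:fields}
Let $X_0,Y_0$ be varieties over two fields of characteristic $p$, whose base changes
$X,Y$ to the algebraic closures are as in Theorem~\ref{thm:open}.
Assume that $\Psi\colon\pi_1(X_0)\ra\pi_1(Y_0)$ restricts to an open homomorphism
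$\pi_1(X)\ra\pi_1(Y)$ which does not factor through a curve. Then $\Psi$ is induced by a
morphism $X_0^\pf\ra Y_0$.
\end{Coro}

The idea that anabelian geometry needs no arithmetic in dimension $\ge 2$ is due to
Bogomolov \cite{B}. For isomorphisms of Galois groups of function fields it was
carried out over $\F$ by Bogomolov--Tschinkel \cite{BT} and Pop \cite{Pop}, and over
all algebraically closed fields in the preprint \cite{OAI}. The corresponding
questions about homomorphisms and sections are raised in \cite{BRT}.
For varieties, rather than function fields, the theorems of Mochizuki \cite{Mo} and
Schmidt--Stix \cite{SS} use the Galois action of the ground field. Over $\F$, Tamagawa
\cite{T} recovered curves of genus zero from their fundamental groups; see
\cite{HYZ} for conjectures on homomorphisms in dimension one. Achinger \cite{A} proved
that connected affine $\F_p$-schemes are $K(\pi,1)$ spaces and that the groups
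$\pi_1(\A^n_k)$ are pairwise nonisomorphic, and suggested that a very strong form of the
anabelian conjectures might hold in characteristic $p$. The theorems above confirm this
in rank $\ge 2$. They say nothing about homomorphisms that factor through a curve.
Unlike \cite{BT}, they use the whole profinite group.

As in \cite{BT}, we dualize $\Psi$ by Kummer theory and recover first one-dimensional
subfields, then a rational structure, and then addition. The role of the multiplicative
group of a field is played by the units of the universal cover of $Y$, which are plentiful
because of wild ramification. The main difficulty in \cite{BT}, finiteness of support, does not arise.
On the other hand, a homomorphism gives no matching of divisorial valuations, and so no induction
on residue fields. We find one-dimensional subfields from free quotients
(Section~\ref{sect:one}), and show that five Kummer classes already determine two functions
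and their difference (Section~\ref{sect:lines}). This produces a ring homomorphism, provided
that $\Psi$ does not behave like a point at infinity (Section~\ref{sect:ring}).
In Section~\ref{sect:inf} we show that such behavior would force ramification inside $X$.

\section{$\ell$-adic characters}
\label{sect:char}

This section collects the linear algebra in which the proof takes place.
Choose a prime $\ell\ne p$, an identification $\Z_\ell(1)(\F)=\Z_\ell$, and an algebraic closure
$\bK$ of $K$. For a subfield $M\subset\bK$ let $\bar M$ be its algebraic closure in
$\bK$, and $G_M=\Aut(\bar M/M)$. For an algebraically closed field $k\subset E\subset\bK$ put
$$
\cH(E):=\varinjlim H^1(W,\Q_\ell),\qquad \cH:=\cH(\bK),
$$
where $W$ runs over normal $k$-varieties with $k(W)\subset E$.
Dominant morphisms of normal varieties are open on $\pi_1$. So the transition maps are
injective, and $\cH(E)\subset\cH$. Elements of $\cH$ are germs of characters of open
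subgroups of $G_K$.

A class $\alpha\in H^1(W,\Q_\ell)$ has a {\em residue} along each prime divisor of a normal
model of $k(W)$, namely its value on the generator of tame inertia. The residues
form a $\Q_\ell$-divisor $\dv(\alpha)$. We call $\alpha$ {\em ramified} if it has a nonzero
residue on some model. The following facts are standard.
\begin{itemize}
\item The Kummer class $[a]$ of a function $a$ has divisor $\dv(a)$. Hence
$\bK^*/k^*\otimes_\Q\Q_\ell\ra\cH$ is injective.
\item On a smooth model, $\alpha$ extends to the complement of the support of
$\dv(\alpha)$ (purity), and $\dv(\alpha)$ has trivial class in $H^2$ (the Gysin sequence).
\item If $M/k$ is finitely generated, a $G_M$-invariant class in $\cH(\bar M)$ comes from a
model of $M$ (transfer).
\end{itemize}

A {\em curve field} is an algebraically closed subfield $E\subset\bK$ of transcendence degree
one over $k$. For $a\in\bK\setminus k$ we write $E(a)=\overline{k(a)}$. By the K\"unneth formula,
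\begin{equation}
\label{eqn:disjoint}
\cH(E)\cap\cH(E')=0\quad\text{ for distinct curve fields } E,E'.
\end{equation}
If $\alpha\in H^1(W,\Q_\ell)$ vanishes on $\Aut(\bK/K'E)$, where $K'=k(W)$ is finite over $K$,
then $\alpha\in\cH(E)$. Indeed, after enlarging $K'$ we have $K'\cap E=k(C)$ for a curve $C$, and
$\alpha$ is a character of $G_{k(C)}$, unramified on the image of $W$.

We write $\alpha\sim\beta$ if $\alpha,\beta\in\cH$ are linearly dependent, or if both lie in $\cH(E)$
for some curve field $E$.

\begin{lemm}
\label{lemm:three}
Let $E_1,E_2,E_3$ be distinct curve fields such that
$$
V:=\cH(E_3)\cap\big(\cH(E_1)\oplus\cH(E_2)\big)\neq 0.
$$
Then there exist a group $G$, which is $\Gm$ or an elliptic curve, and nonconstant points
$a\in G(E_1)$, $b\in G(E_2)$, with $a-b\in G(E_3)$ and
$$
V=\{a^*\xi-b^*\xi\,\,|\,\,\xi\in H^1(G,\Q_\ell)\}.
$$
For $\xi\ne0$, each of $a^*\xi,b^*\xi$ is ramified if and only if $G=\Gm$.
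\end{lemm}

\begin{proof}
Take finitely many relations $\alpha_1-\alpha_2-\alpha_3=0$, with $0\ne\alpha_i\in\cH(E_i)$.
Choose smooth curves carrying the classes $\alpha_i$, let $J$ be the product of their three generalized
Jacobians, and let $a_i\in J(E_i)$ be the tautological point of the $i$-th factor.
For each relation there is a $\xi\in H^1(J,\Q_\ell)$ with $\alpha_i=a_i^*\xi$.
Then $c^*\xi=0$, where $c=a_1-a_2-a_3\colon W\ra J$.

Let $J_0$ be the subgroup generated by
differences of values of $c$. An alternating sum $W^{2n}\ra J_0$ is dominant for large $n$. So
$\xi$ vanishes on $J_0$ and descends to $J/J_0$, where $c$ is constant.
The loci $\Gamma_i\subset J/J_0$ of the $a_i$ are curves. Since $E_1\ne E_2$, the closure of
$\Gamma_1-\Gamma_2$ is a translate of $\Gamma_3$. Hence all three are cosets of one connected
one-dimensional subgroup $G$, and we translate them to $G$. This gives the stated form for
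every finite-dimensional subspace of $V$. In particular $\dim(V)\le2$, and we may take $V$ itself.
\end{proof}

\section{Fundamental groups}
\label{sect:fund}

Let $Y=\Spec(R)$ be a connected affine scheme over $\F$ and $\Spec(\tR)$ its universal
pro-finite \'etale cover. The group $\pi_1(Y)$ acts on $\tR$ with invariants $R$, and every monic
separable polynomial over $\tR$ splits into linear factors. We say that $y\in\tR$ {\em avoids} $z$
if $y-z$ is a unit, and that $y$ is {\em exceptional} if it avoids $0$ and $1$.
The next lemma is the familiar trick of Abhyankar; compare \cite{Ke} and \cite{A}.

\begin{lemm}
\label{lemm:units}
For $z_1,\ldots,z_n\in\tR$ and $u\in\tR^*$ the polynomial
$$
T\cdot\prod_{j}(T-z_j)^p-u
$$
is separable, and its roots avoid $0,z_1,\ldots,z_n$. In particular, every element of
$\tR$ is a sum of two units, and every unit has the form $x(x-1)^p$ with $x$ exceptional.
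\end{lemm}

\begin{proof}
The derivative $\prod_j(T-z_j)^p$ is invertible modulo the polynomial.
\end{proof}

Let $\Psi\colon\pi_1(X)\ra\pi_1(Y)$ be a continuous homomorphism; we also view it as a homomorphism
from $G_K$. By the definition of $\pi_1$, it is induced by a morphism $X^\pf\ra Y$ if and only if
the map $R\ra\mathcal O(X)^\pf$ extends to a ring homomorphism
\begin{equation}
\label{eqn:equiv}
f\colon\tR\ra\bK,\quad\text{ with }\quad f\circ\Psi(g)=g\circ f\quad\text{ for all } g\in G_K.
\end{equation}
From now on $f$ denotes such a ring homomorphism.

The $\ell$-power roots of a unit $u\in\tR^*$ define a character of its stabilizer in $\pi_1(Y)$.
Composing with $\Psi$ we obtain a homomorphism
$$
\Psi^*\colon\tR^*\ra\cH,\qquad \Psi^*(\Psi(g)u)=g\,\Psi^*(u).
$$
Each class $\Psi^*(u)$ lives on a finite \'etale cover of $X$. So it has no residues at valuations
lying over prime divisors of $X$. For exceptional $x$ put
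$$
T(x):=\Q_\ell\,\Psi^*(x)+\Q_\ell\,\Psi^*(x-1).
$$
We will show that the following conditions characterize homomorphisms induced by morphisms of rank $\ge2$:
\begin{itemize}
\item[(A)] $\dim T(x)\ne1$, for all exceptional $x$;
\item[(B)] there are units $u_1,u_2$ and distinct curve fields $E_1,E_2$ such that
$0\ne\Psi^*(u_i)\in\cH(E_i)$;
\item[(C)] $\Psi^*(u)$ is ramified, for some unit $u$.
\end{itemize}

\begin{exam}
\label{exam:geom}
If $f$ satisfies \eqref{eqn:equiv}, then $\Psi^*(u)=\lambda[f(u)]$, where $\lambda\in\Z_\ell^*$ depends only on
the restriction of $f$ to $\F$. This gives (A). If the rank is at least two then, since units generate $\tR$, some two units
have algebraically independent images. So (B) and (C) hold. By (B) and \eqref{eqn:disjoint}, $\Psi$ does not
factor through a curve.
\end{exam}

\section{One-dimensional subfields}
\label{sect:one}

Over $\mathbb C$, the next proposition belongs to the circle of results of Siu, Beauville and Arapura, proved by
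Hodge theory (see \cite{Be}, \cite{Ar}). We include a proof in characteristic $p$. Like those in \cite{Be}, \cite{Ar}, it
uses cohomology of rank one local systems. Ramification is removed by a count of relations of the kind used in \cite{OO}.

Recall that closed subgroups of a free pro-$\ell$-group are free, so that the abelian ones are procyclic.
A finitely generated closed normal subgroup of infinite index in a nonabelian free pro-$\ell$-group is trivial
\cite[Chapters 7, 8]{RZ}.

\begin{prop}
\label{prop:fibr}
Let $W$ be a normal variety with $k(W)$ finite over $K$, and let $\rho\colon\pi_1(W)\ra F$ be a surjection
onto a nonabelian free pro-$\ell$-group. Then $\rho^*H^1(F,\Q_\ell)\subset\cH(E)$, for some curve field $E$.
\end{prop}

\begin{proof}
The maximal pro-$\ell$-quotient of $\pi_1$ of a variety over an algebraically closed field of characteristic $p$
is finitely generated. We may replace $W$ by a generically finite cover, and $F$ by the resulting open subgroup.
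By \cite{dJ}, we may thus assume that $W$ is the complement of a strict normal crossings divisor in a smooth projective variety.

\smallskip
{\em Removing ramification.}
Let $I_1,\ldots,I_r\subset F$ be the nontrivial images of the inertia groups of boundary components.
By Abhyankar's lemma, the image of the local fundamental group at any point of the boundary is abelian,
and generated by conjugates of some of the $I_j$. Being a procyclic pro-$\ell$-group, it is trivial or equal to one of these conjugates.
So the inertia group of every divisorial valuation maps trivially, or into a conjugate of some $I_j$.

Choose an open normal subgroup $F_1\subset F$, of index $n\ge2$, such that $[I_j:I_j\cap F_1]\ge2r$ for all $j$.
It is free of rank $\ge n+1$, and the procyclic subgroups $F_1\cap gI_jg^{-1}$ form at most $n/2$
conjugacy classes in $F_1$. The quotient of $F_1$ by these subgroups therefore has a presentation
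with at least two more generators than relations. This property passes to open subgroups.
Let $Z$ be a smooth projective alteration of the cover defined by $F_1$. By purity, we get a surjection
$$
\pi_1(Z)\ra Q
$$
which factors through $\rho$, where $Q$ is a pro-$\ell$-group with $d$ generators and at most $d-2$ relations.

\smallskip
{\em An abelian variety.}
Choose a surjection $\eta\colon Q\ra\Z_\ell$, and let $\gamma$ be the generator of the target,
so that $\Lambda=\Z_\ell[[\gamma-1]]$ is its completed group ring. For a power $N$ of $\ell$, let
$\mathfrak p\subset\Lambda$ be generated by the cyclotomic polynomial $\Phi_N(\gamma)$, and put
$\cL=\Lambda_{\mathfrak p}/\mathfrak p=\Q_\ell(\zeta_N)$.
Cocycles of $Q$ with values in $\cL$ form an $\cL$-space of dimension $\ge2$. Hence $H^1(Q,\cL)\ne0$.

Cocycles of $\pi_1(Z)$ with values in $\cL$, or in $\Lambda_{\mathfrak p}/\mathfrak p^2$, are homomorphisms from one
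finitely generated $\Lambda$-module, the Alexander module of $\eta$. For large $N$ this module is free at $\mathfrak p$.
Then every cocycle lifts from $\cL$ to $\Lambda_{\mathfrak p}/\mathfrak p^2$. The latter is the
self-extension of $\cL$ with class $\eta$, so that
$$
\eta\cup H^1(Z,\cL)=0.
$$
Let $Z_N\ra Z$ be the cyclic \'etale cover of degree $N$ defined by $\eta$, and let $A$ be the
quotient of $\Alb(Z_N)$ by the image of $\Phi_N(\gamma)$. Then
$$
H^1(A,\Q_\ell)=H^1(Z,\cL)\subset H^1(Z_N,\Q_\ell).
$$
Thus $A\ne0$. As $H^2(A)=\wedge^2H^1(A)$, the pullback $\theta$ of a very ample class of $A$
satisfies $\eta\cup\theta=0$ on $Z_N$.

\smallskip
{\em The image of $Z_N\ra A$ is a curve.}
Otherwise, take a general complete intersection surface $S\subset Z_N$. Then $\eta|_S\ne0$ and $(\theta|_S)^2>0$.
By Bertini's theorem, $\theta|_S$ is a multiple of an irreducible curve $\Gamma$. Let $i\colon\tilde\Gamma\ra S$
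be its normalization. By the Hodge index theorem, no nonconstant morphism to an abelian variety contracts $\Gamma$.
So $\Gamma$ generates $\Alb(S)$, and $i^*$ identifies $H^1(S,\Q_\ell)$ with the rational Tate module of an abelian
subvariety of the Jacobian of $\tilde\Gamma$. The cup product is nondegenerate on such a subspace.
Hence $i_*i^*\eta\ne0$, which contradicts $\eta\cup\theta=0$.

\smallskip
Let $E$ be the curve field defined by this image, and $K'=k(Z_N)$. The subgroup $F_2=\rho(G_{K'})$ is open in $F$. Put
$$
F_3=\rho(\Aut(\bK/K'E)).
$$
This is a normal subgroup of $F_2$. It is finitely generated, being a quotient of $\pi_1$ of a variety over $E$.
A nonzero class in $H^1(Q,\cL)$ gives a nonzero character of $F_2$ lying in
$H^1(A,\Q_\ell)\subset\cH(E)$, and this character vanishes on $F_3$. So $F_3$ has infinite index, and is trivial.
Thus all characters of $F$ vanish on $\Aut(\bK/K'E)$.
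\end{proof}

An exceptional $x\in\tR$ maps a finite cover of $Y$ to $\P^1_\F\setminus\{0,1,\infty\}$, whose pro-$\ell$ fundamental group is free.
If $\dim T(x)=2$, the corresponding open subgroup of $\pi_1(X)$ has nonabelian image in this group.
Therefore, for {\em every} $\Psi$,
\begin{equation}
\label{eqn:steinberg}
\Psi^*(x)\sim\Psi^*(x-1),\quad\text{ for all exceptional } x.
\end{equation}

\section{Lines}
\label{sect:lines}

Bogomolov and Tschinkel observed that projective lines in $K^*/k^*$ can be found by intersecting shifted
one-dimensional subfields \cite{BT-milnor}; Cadoret and Pirutka \cite{CP} extended this to characteristic $p$.
We need a version for $\ell$-adic classes which involves only five of them.

\begin{prop}
\label{prop:five}
Let $E\ne E'$ be curve fields. Let $\alpha_0,\alpha_1\in\cH(E)$ be linearly independent and ramified,
let $\beta_0,\beta_1\in\cH(E')$ be linearly independent, and let $\delta\in\cH$ satisfy
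$$
\delta-\beta_i\sim\alpha_i-\beta_i,\quad i=0,1.
$$
Then there exist $s\in E\setminus k$, $t\in E'\setminus k$ and $\lambda\in\Q_\ell^*$ such that
$$
\alpha_i=\lambda[s-i],\qquad\beta_i=\lambda[t-i],\qquad\delta=\lambda[s-t].
$$
\end{prop}

\begin{proof}
We first show that
\begin{equation}
\label{eqn:notsplit}
\delta\notin\cH(E)\oplus\cH(E').
\end{equation}
Assume otherwise. A curve field $E_i$ with $\alpha_i-\beta_i\in\cH(E_i)$ differs from $E$ and $E'$, and
the space $V$ of Lemma~\ref{lemm:three} is then a line, since $\alpha_i$ is ramified. So in all cases
$\delta-\beta_i=c_i(\alpha_i-\beta_i)$, for some $c_i\in\Q_\ell$. This gives $c_0\alpha_0=c_1\alpha_1$ and
$(1-c_0)\beta_0=(1-c_1)\beta_1$, which is impossible.

By \eqref{eqn:notsplit}, the classes $\delta-\beta_i$ and $\alpha_i-\beta_i$ are independent. Hence they lie in $\cH(E_i)$,
for a curve field $E_i\ne E,E'$. We have $E_0\ne E_1$, because $\beta_0-\beta_1\notin\cH(E_0)$.
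Lemma~\ref{lemm:three} gives $a_i\in E^*$, $b_i\in E'^*$ and $\lambda_i\in\Q_\ell^*$ with
$$
\alpha_i=\lambda_i[a_i],\qquad\beta_i=\lambda_i[b_i],\qquad E_i=E(a_i/b_i).
$$
Let $\Gamma,\Gamma'\subset\Gm^2$ be the loci of $(a_0,a_1)$ and $(b_0,b_1)$. The curve $\Gamma$ is not a coset of a subgroup,
so its stabilizer in $\Gm^2(k)$ has finite order $n$. After replacing all $a_i,b_i$ by their $n$-th powers,
the stabilizer is trivial. Let $C,C'$ be the smooth projective models of $\Gamma,\Gamma'$, and $M=k(C\times C')$.

The class $\delta$ lies in $\cH(\bar M)$. Each $g\in G_M$ fixes $\beta_i$ and preserves $E_i$, so that
$$
g\delta-\delta\in\cH(E_0)\cap\cH(E_1)=0.
$$
Thus $\delta$ is defined on an open subset of $C\times C'$. By \eqref{eqn:notsplit} and the K\"unneth formula, $\dv(\delta)$ has a
component $\Delta$ dominating both factors. The class $\delta-\beta_i\in\cH(E_i)$ has a nonzero residue along $\Delta$,
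so $a_i/b_i$ is constant on $\Delta$, for $i=0,1$. Hence $\Delta$ is the graph of a translation taking $\Gamma$ to $\Gamma'$.
There is only one such translation. Rescaling the $b_i$ by constants, we may assume that $C'=C$, that $a_i$ and $b_i$ are the same function on the two
factors, and that
$$
\dv(\delta)=\lambda\Delta-\mathfrak d\times C-C\times\mathfrak d',\qquad\lambda\ne0,
$$
where $\Delta$ is the diagonal. This divisor is cohomologically trivial. So $\Delta$ has no component in
$H^1(C)\otimes H^1(C)$, i.e., $C=\P^1$, and $\deg(\mathfrak d)=\deg(\mathfrak d')=\lambda$.

We claim that $a_i$ has only one zero and only one pole. By L\"uroth's theorem, $M\cap E_i=k(w)$, for a pencil $w$ on $\P^1\times\P^1$.
The class $\delta-\beta_i$ is $G_M$-invariant, so it comes from $k(w)$. It therefore has a nonzero residue along every component of
the member of the pencil which contains $\Delta$. On these components $a_i/b_i$ is a finite nonzero constant,
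so none of them is a fiber of a projection to $C$. Thus this member is supported on $\Delta$, and all base points of $w$
lie on $\Delta$. If $P,P'$ are both zeros, or both poles, of $a_i$, then $(P,P')$ lies on the zero divisor and on the polar divisor
of $a_i/b_i$. It is a base point, so $P=P'$.

Let $S_i\subset C$ be the two-point support of $\dv(a_i)$. For $P\notin S_i$, the function $a_i/b_i$ is nonconstant
on $P\times C$ and on $C\times P$, so $\delta$ has no residue there. Hence $\mathfrak d$ and $\mathfrak d'$ are supported on $S_0\cap S_1$.
Since $\alpha_0,\alpha_1$ are independent, $S_0\ne S_1$. Choose a coordinate on $C$ with $S_i=\{i,\infty\}$, and call it $s$, resp. $t$,
on the two factors. Then
$$
\delta=\lambda[s-t],\qquad\alpha_i=\mu_i[s-i],\qquad\beta_i=\mu_i[t-i],
$$
for some $\mu_i$. Finally,
$$
(\lambda-\mu_i)[t-i]=(\delta-\beta_i)-\lambda\Big[\frac{s-i}{t-i}-1\Big]\in\cH(E_i),
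$$
so that $\mu_i=\lambda$.
\end{proof}

\begin{lemm}
\label{lemm:unique}
Let $s,s'\in\bK\setminus k$ and $\lambda,\lambda'\in\Q_\ell^*$ satisfy $\lambda[s-i]=\lambda'[s'-i]$, for $i=0,1$.
Then $s'=s^{p^e}$ and $\lambda=p^e\lambda'$, for some $e\in\Z$.
\end{lemm}

\begin{proof}
The ratio $\lambda/\lambda'$ is rational. Twisting $s$ by Frobenius, we may assume that it equals $m/n$, with $m,n$ prime to $p$.
On the curve with function field $k(s,s')$ we get
$$
m\,\frac{ds}{s}=n\,\frac{ds'}{s'},\qquad m\,\frac{ds}{s-1}=n\,\frac{ds'}{s'-1}.
$$
One of $ds,ds'$ is nonzero, hence both are. Dividing the two equations gives $s=s'$, and then $\lambda=\lambda'$.
\end{proof}

\section{The ring structure}
\label{sect:ring}

The aim of this section is the following criterion.

\begin{prop}
\label{prop:crit}
If $\Psi$ satisfies {\rm (A), (B)} and {\rm (C)}, then it is induced by a morphism $X^\pf\ra Y$ of rank $\ge2$.
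Any two morphisms inducing $\Psi$ differ by a power of Frobenius.
\end{prop}

At first we assume only (A) and (B). Let $\cX$ be the set of exceptional $x$ with $T(x)\ne0$.
By Lemma~\ref{lemm:units}, (A) and \eqref{eqn:steinberg}, every nonzero class $\Psi^*(u)$ lies in $\cH(E_u)$, for
a unique curve field $E_u$.

A statement holds for {\em general} $y$ if it holds for all units $y$ satisfying some finite set of conditions of the form
$$
y\,\text{ avoids }\,z,\qquad\Psi^*(vy)\notin\cH(E),
$$
with $z\in\tR$, $v\in\tR^*$ and $E$ a curve field. This family of conditions is preserved when $y$ is multiplied by a fixed unit.
A general $y$ lies in $\cX$.

\begin{lemm}
\label{lemm:general}
Any finite set of such conditions has a solution.
\end{lemm}

\begin{proof}
Consider $y=y_0u_1^au_2^b$, with $u_1,u_2$ as in (B) and $0\le a,b\le n$. By Lemma~\ref{lemm:units}, we can choose $y_0$ so that all these elements
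satisfy the conditions of the first kind. A condition of the second kind fails on a set of pairs $(a,b)$ contained in a line,
since $\Psi^*(u_1)$ and $\Psi^*(u_2)$ do not both lie in $\cH(E)$. It remains to take $n$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
If $E_u\ne E_v$, then $E_u,E_v,E_{u/v}$ are distinct, and by Lemma~\ref{lemm:three} the classes $\Psi^*(u),\Psi^*(v)$ are
both ramified or both unramified. By (B) and (C), all nonzero classes $\Psi^*(u)$ are ramified.

Call $x,y\in\cX$ a {\em good pair} if $x$ avoids $y$ and $E_x\ne E_y$. By \eqref{eqn:steinberg} for $(x-i)/(y-i)$,
Proposition~\ref{prop:five} applies to
$$
\alpha_i=\Psi^*(x-i),\qquad\beta_i=\Psi^*(y-i),\qquad\delta=\Psi^*(x-y).
$$
Any two elements of $\cX$ form good pairs with a general $y$. So, by Lemma~\ref{lemm:unique}, we can use the same $\lambda$
for all good pairs. We obtain a unique map $f\colon\cX\ra\bK\setminus k$ such that
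\begin{equation}
\label{eqn:def}
\Psi^*(x-i)=\lambda[f(x)-i],\quad i=0,1.
\end{equation}
For a good pair we also have $\Psi^*(x-y)=\lambda[f(x)-f(y)]$. Uniqueness in \eqref{eqn:def} gives
$$
f(1-x)=1-f(x)\,\,\text{ for } x\in\cX,\qquad f(x/y)=f(x)/f(y)\,\,\text{ for good pairs}.
$$

\smallskip
{\em Multiplication.}
For $x\in\cX$ and general $y$ the pair $xy,y$ is good, so $f(xy)=f(x)f(y)$. By iteration,
$$
f(x_1\cdots x_ny)=f(x_1)\cdots f(x_n)f(y),
$$
for $x_j\in\cX$ and general $y$. Thus $\prod_jf(x_j)$ depends only on $\prod_jx_j$.
Every unit $u=(uy)\cdot y^{-1}$ is a product of two elements of $\cX$. So $f$ extends to a homomorphism
$\tR^*\ra\bK^*$, and $\Psi^*(u)=\lambda[f(u)]$.

\smallskip
{\em Addition.}
We claim that
\begin{equation}
\label{eqn:add}
f(v-u)=f(v)-f(u),\quad\text{ whenever } u,v,v-u\in\tR^*.
\end{equation}
We know this when $u/v\in\cX$. Otherwise, $x=u/v$ has $T(x)=0$. Choose $y\in\cX$ avoiding $x$.
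Then $x/y$ and $(1-y)/(1-x)$ lie in $\cX$, and
$$
f(y)-f(x)=f(y-x)=f(1-x)-f(1-y)=f(1-x)-1+f(y).
$$
So $f(1-x)=1-f(x)$, as claimed.

Now let $v_1+\cdots+v_n=0$ be a relation among units. Choose $y$ avoiding all partial sums. By \eqref{eqn:add},
$$
f(y)=f(y-v_1-\cdots-v_n)=f(y)-\sum_jf(v_j).
$$
Hence $\sum_jf(v_j)=0$. Since units generate $\tR$ additively, $f$ extends to a ring homomorphism $\tR\ra\bK$.

\smallskip
{\em Conclusion.}
Uniqueness in \eqref{eqn:def} shows that $f$ satisfies \eqref{eqn:equiv}. In particular, $f(R)\subset K^\pf$.
Let $\nu$ be a valuation of $\bK$ over a prime divisor of $X$. The classes $\Psi^*(u)$ have no residue at $\nu$,
so $\nu(f(u))=0$ for all units, and $\nu\ge0$ on $f(\tR)$. As $X$ is normal, $f(R)\subset\mathcal O(X)^\pf$.
The elements $f(u_1),f(u_2)$ are algebraically independent over $k$ and integral over $f(R)$, so the rank is at least two.

If $f'$ also satisfies \eqref{eqn:equiv}, then $\Psi^*(u)=\lambda'[f'(u)]$, by Example~\ref{exam:geom}.
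Lemma~\ref{lemm:unique} gives $\lambda=p^e\lambda'$ and $f'(x)=f(x)^{p^e}$ for all $x\in\cX$, hence for all $x\in\tR$.
\end{proof}

\section{Points at infinity}
\label{sect:inf}

An exceptional $x$ with $\dim T(x)=1$ imitates a function which tends to $0$, $1$ or $\infty$.
In this section we rule this out, assuming only that two coordinates are under control.

\begin{prop}
\label{prop:inf}
Let $Y\ra\A^2_\F=\Spec(B)$ be a morphism. If the composite $\pi_1(X)\ra\pi_1(\A^2_\F)$ is induced by a morphism of rank two,
then $\Psi$ satisfies {\rm (A), (B)} and {\rm (C)}.
\end{prop}

We have equivariant ring homomorphisms $\tB\ra\tR$, which we omit from the notation, and $\tB\ra\bK$, written $z\mapsto\bar z$.
After multiplying $\Psi^*$ by a scalar,
$$
\Psi^*(z)=[\bar z],\quad\text{ for } z\in\tB^*.
$$
Conditions (B) and (C) follow from Example~\ref{exam:geom}.

A {\em frame} is a finite subset of $\tB$ whose elements avoid each other. Lemma~\ref{lemm:general}, applied to $\tB$, gives a frame
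$$
Z_0=\{0,1,b_1,b_2\}
$$
with $\bar b_1,\bar b_2$ algebraically independent over $k$.

\begin{lemm}
\label{lemm:value}
Let $Z$ be a frame containing a translate of $Z_0$. Let $t\in\tR$ avoid $Z$, and put $\beta_z=\Psi^*(t-z)$, for $z\in Z$.
Then there is a unique $\tau\in\bK\cup\{\infty\}$ such that:
\begin{itemize}
\item if $\tau\ne\infty$, then $\beta_z=[\tau-\bar z]$ for all $z\in Z$ with $\bar z\ne\tau$;
\item if $\tau=\infty$, then all $\beta_z$ are equal.
\end{itemize}
\end{lemm}

\begin{proof}
We may assume that $Z_0\subset Z$. If two values of $\tau$ were admissible, all $\bar z$ would lie on one affine $k$-line in $\bK$.
This is false for $Z_0$, which proves uniqueness.

Put $\pi_{zz'}=[\bar z-\bar z']$. By \eqref{eqn:steinberg} for $(t-z)/(z'-z)$,
\begin{equation}
\label{eqn:pair}
\beta_z-\pi_{zz'}\sim\beta_{z'}-\pi_{zz'}.
\end{equation}

Suppose first that, for some pair $z_1,z_2$, the two classes in \eqref{eqn:pair} are independent. They lie in some $\cH(E')$.
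Choose $z_3\in Z$ so that $x=(z_3-z_1)/(z_2-z_1)$ has $\bar x\notin E'$, and put $y=(t-z_1)/(z_2-z_1)$.
Proposition~\ref{prop:five} applies to the classes of $x-i$, $y-i$ and $x-y$. By Lemma~\ref{lemm:unique}, we may take $\lambda=1$ and $s=\bar x$.
We obtain $\tau\in\bK\setminus\{\bar z_1,\bar z_2,\bar z_3\}$ such that
$$
\beta_{z_j}=[\tau-\bar z_j],\quad j=1,2,3,
$$
and such that $\bar x$ and $(\tau-\bar z_1)/(\bar z_2-\bar z_1)$ are algebraically independent.
Let $z$ be another element of $Z$, with $\bar z\ne\tau$, and put $w_j=(\tau-\bar z_j)/(\bar z-\bar z_j)$. If $w_j\notin k$,
then \eqref{eqn:pair} gives $\beta_z-\pi_{zz_j}\in\cH(E(w_j))$, and therefore
$$
\beta_z-[\tau-\bar z]=\beta_z-\pi_{zz_j}-[w_j-1]\in\cH(E(w_j)).
$$
The affine map $\zeta\mapsto(\bar z-\zeta)/(\tau-\bar z)$ sends $\bar z_j$ to $1/(w_j-1)$ and $\tau$ to $-1$.
So $k(w_1,w_2,w_3)$ contains the two independent ratios above, and two of the $w_j$ are algebraically independent.
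By \eqref{eqn:disjoint}, $\beta_z=[\tau-\bar z]$.

Suppose now that the classes in \eqref{eqn:pair} are always dependent. Then, whenever $\beta_z\ne\beta_{z'}$, the point $\pi_{zz'}$
lies on the affine line joining them. The six points $\pi_{zz'}$, for $z,z'\in Z_0$, are affinely independent.
If $\beta_z$ takes $m$ values on $Z_0$, it follows that at most $m$ pairs have $\beta_z\ne\beta_{z'}$.
For $m=2,3,4$ there are at least $3,5,6$ such pairs. Hence $\beta_z$ has a constant value $\beta$ on $Z_0$.
If $\beta_z\ne\beta$ for some $z\in Z$, then the four points $\pi_{zz'}$, $z'\in Z_0$, are collinear.
The ratios of the elements $\bar z-\bar z'$ then lie in one curve field, and this field contains $\bar b_1$ and $\bar b_2$, a contradiction.
So $\tau=\infty$ is admissible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:inf}]
Subtracting a suitable element of $\F$ from a coordinate on $\A^2_\F$, we find $b_0\in B$ such that $\bar b_0$ is nonzero and vanishes along
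a prime divisor of $X$. Then
\begin{equation}
\label{eqn:forbidden}
[\bar b_0]\notin\Psi^*(\tR^*).
\end{equation}
Put $S_0=Z_0\cup(Z_0+b_0)$. By Lemma~\ref{lemm:units}, there is a $b\in\tB$ such that every element of $S_0+b$ avoids $S_0$. Put
$$
S=S_0\cup(S_0+b),\qquad h(T)=T\cdot\prod_{z\in S}(T-z)^p.
$$
Note that $0\in S$. Let $S'\subset\tB$ be the set of roots of the separable polynomial $h-1$; they avoid $S$.

Let $x\in\tR$ be exceptional, and choose $t\in\tR$ with $h(t)=x$. Then $t$ avoids $S\cup S'$.
Let $\tau$ be given by Lemma~\ref{lemm:value} for the frame $Z_0\cup(Z_0+b)$. Each $z\in S\cup S'$ forms a frame together with $Z_0$
or with $Z_0+b$. By uniqueness, the conclusion of the lemma holds with this $\tau$ on all of $S\cup S'$. There are four cases:
\begin{itemize}
\item $\tau=\bar z$, with $z\in S$. One of $z\pm b_0$ is an element $z'\in S$, and $\Psi^*(t-z')=[\bar b_0]$.
This contradicts \eqref{eqn:forbidden}.
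\item $\tau=\bar z$, with $z\in S'$. Then $\Psi^*(x)=[\bar h(\tau)]=0$.
\item $\tau=\infty$. Then $\Psi^*(x)=\Psi^*(x-1)$, since $h$ and $h-1$ are monic of the same degree.
\item Otherwise, $\Psi^*(x-i)=[\bar h(\tau)-i]$ for $i=0,1$, and $\dim T(x)\ne1$.
\end{itemize}
Thus $\dim T(x)=1$ implies that $\Psi^*(x)=0$ or $\Psi^*(x)=\Psi^*(x-1)$.
Since $T(1-x)=T(x)$, and the two classes do not both vanish, the second alternative always holds.
It then holds for $1/x$ as well, which gives $\Psi^*(x-1)=0$. So $T(x)=0$, a contradiction. This proves (A).
\end{proof}

\section{Proof}
\label{sect:proof}

We now assemble the results. Steps 1--4 prove Theorem~\ref{thm:open}.

\

{\em Step 1.}
The finite \'etale covers of $Y$ are normal varieties over $l$, and $\Psi$ is open. Hence
$$
\Psi^*\colon\tR^*/l^*\otimes\Q_\ell\ra\cH
$$
is injective. For a nonconstant $x$, the functions $x-c$, $c\in l$, are multiplicatively independent modulo $l^*$.
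So (A) holds, and each nonconstant unit $u$ has a curve field $E_u$.
Moreover, a nonconstant exceptional $x$ is determined by $\Psi^*(x)$ and $\Psi^*(x-1)$:
the equations $x'=cx$ and $x'-1=c'(x-1)$ force $x'=x$.

\

{\em Step 2.}
Assume that (B) fails, i.e., that all $E_u$ are equal to one field $E$. By equivariance, $E$ is stable under $G_K$, so that $E\cap K=k(C)$ is
one-dimensional. An element $g\in\Aut(\bK/KE)$ acts trivially on $\cH(E)$. By Step~1, $\Psi(g)$ fixes all
exceptional elements. These generate $\tR$, by Lemma~\ref{lemm:units}, so $\Psi(g)=1$. Thus $\Psi$ factors through a curve.

\

{\em Step 3.}
Assume (B). We prove (C) by contradiction. Let $I\subset l$ consist of $0$, $1$ and a third element. By Lemma~\ref{lemm:general},
there are $x,y\in\cX$ which avoid $I$ and each other, with $E:=E_x$ different from $E':=E_y$. For $c\in I$ put
$$
\alpha_c=\Psi^*(x-c),\qquad\beta_c=\Psi^*(y-c),\qquad\delta=\Psi^*(x-y).
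$$
By (A) and \eqref{eqn:steinberg}, we have $\alpha_c\in\cH(E)$ and $\beta_c\in\cH(E')$, and the classes $\alpha_c-\beta_c$, $\delta-\beta_c$ lie in $\cH(E_c)$,
for pairwise distinct curve fields $E_c\neq E,E'$. All these classes are unramified. So Lemma~\ref{lemm:three} gives elliptic curves $G_c$ and points
$a_c\in G_c(E)$, $b_c\in G_c(E')$, with $a_c-b_c\in G_c(E_c)$.

In particular, $G_{EE'}$ preserves each $E_c$. It fixes $\delta$, since $g\delta-\delta\in\cH(E_0)\cap\cH(E_1)$.
Hence $\delta$ is an unramified class on a product of two projective curves, and
$$
\delta=\delta'+\delta''\in\cH(E)\oplus\cH(E').
$$
By Lemma~\ref{lemm:three}, $\delta'=a_c^*\xi_c$ and $\beta_c-\delta''=b_c^*\xi_c$, for some $\xi_c$.
If $\delta'=0$, then all $\beta_c$ are equal, which is false. So the three planes $a_c^*H^1(G_c,\Q_\ell)$ have a
nonzero vector in common. They are the rational Tate modules of elliptic curves in one Jacobian, and therefore coincide.
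But they contain the three independent classes $\alpha_c$. This proves (C).

\

{\em Step 4.}
By Proposition~\ref{prop:crit}, $\Psi$ is induced by a morphism of rank $\ge2$, unique up to Frobenius.
By Example~\ref{exam:geom}, the two alternatives of the theorem exclude each other.
Since $\Psi^*$ vanishes on $l^*$, we have $f(l)\subset k$. Suppose that $f(z)=0$, and choose $y\in\cX$ with $y+z$ exceptional.
Then $f(y+z)=f(y)$, so $y+z=y$, by Step~1. Thus $f$ is injective and the morphism is dominant.

\

{\em Step 5.}
We prove Theorem~\ref{thm:all}. Given a morphism of rank $\ge2$, choose two elements of $R$ whose images are algebraically independent over $k$.
The resulting map $X^\pf\ra\A^2_\F$ is a dominant morphism to $\A^2_k$, followed by a base change which is surjective on $\pi_1$.
So it is open on $\pi_1$, and $\Psi$ is nondegenerate, by Example~\ref{exam:geom}.

Conversely, let $\Psi$ be nondegenerate. Theorem~\ref{thm:open} for $\A^2_\F$ gives the hypothesis of Proposition~\ref{prop:inf}.
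Proposition~\ref{prop:crit} then gives existence and uniqueness of the morphism.

\

{\em Step 6.}
It remains to deduce the corollaries. If $X$ is affine of dimension $\ge2$, the canonical map $X^\pf\ra X$ has rank $\ge2$.
So the identity of $\pi_1(X)$ is nondegenerate, does not factor through a curve, and is induced only by Frobenius twists of this map.

A section of $\pi_1(Y)\ra\pi_1(X)$ is therefore nondegenerate. It comes from a morphism $X^\pf\ra Y$, and exactly one Frobenius twist
of this morphism lies over $X$. This proves Corollary~\ref{coro:section}.

An isomorphism $\Psi$ as in Corollary~\ref{coro:isom} does not factor through a curve, since the identity does not.
It is thus induced by a morphism of rank $\ge2$ over $l\hookrightarrow k$, and $\dim(Y)\ge2$. The same argument applies to $\Psi^{-1}$, and
both composites are powers of Frobenius.

In Corollary~\ref{coro:fields}, let $K_0$ be the function field of $X_0$. The group $G_{K_0}$ acts on $\bK$, and $\pi_1(Y_0)$ acts on $\tR$.
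Theorem~\ref{thm:open} gives an $f$ satisfying \eqref{eqn:equiv}. For $g\in G_{K_0}$, the map $g^{-1}\circ f\circ\Psi(g)$ also satisfies \eqref{eqn:equiv},
so it equals ${\rm Frob}^{e(g)}\circ f$, for a unique $e(g)\in\Z$. The map $e$ is a homomorphism. It vanishes, because every element of $G_{K_0}$ lies in a quotient
of $\hat\Z$, and there are no nonzero abstract homomorphisms $\hat\Z\ra\Z$. Thus $f$ is $G_{K_0}$-equivariant, and we pass to invariants. \qed

\end{document}
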